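\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\eve}{{\bar0}}
\newcommand{\odd}{{\bar1}}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\MM}{\mathtt{M}}
\newcommand{\QQ}{\mathtt{Q}}
\newcommand{\Irr}{\mathsf{Irr}}
\newcommand{\Ann}{\mathsf{Ann}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\GK}{\mathsf{GKdim}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
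\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Simple Supermodules of Queer Lie Superalgebras]{Simple Supermodules and Primitive Ideals of Queer Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the primitive ideals of the enveloping superalgebra of the queer Lie superalgebra $\q(n)$ over $\C$, by an explicit rule of Robinson--Schensted type. For each primitive ideal we construct a bijection between the simple supermodules with that annihilator and the simple $\gl_n$-modules with an explicit annihilator. This classifies all simple $\q(n)$-supermodules in terms of the even part. In odd characteristic we show that, for every $p$-character, a restricted Lie superalgebra has as many simple supermodules, up to parity change, as its even part has simple modules.
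\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with describing all simple supermodules of a Lie superalgebra in terms of the simple modules of its even part. For a quasireductive supergroup $\G$, the Borel--Weil theorem of T.~Shibata \cite{Shi20} does this for the simple $\G$-supermodules: each is the socle of an induced supermodule $H^0(\lambda)$, and so is labelled by a simple module of $\G_\ev$. The Lie superalgebra $\g$ of $\G$ has many more simple supermodules, and most of them have no highest weight. Over $\C$ their classification splits into two problems. One has to classify their annihilators, the \emph{primitive ideals} of $U(\g)$, and then the simple supermodules with a given annihilator.

For reductive Lie algebras, M.~Duflo \cite{Duf77} showed that every primitive ideal is the annihilator of a simple highest weight module. For $\gl_n$, A.~Joseph and D.~Vogan decided when two such annihilators coincide, using the Robinson--Schensted algorithm; see \cite{Jan83}. In 1992 I.~Musson \cite{Mus92} extended Duflo's theorem to classical Lie superalgebras. For Lie superalgebras of type I, which have a distinguished parabolic subalgebra as in \cite[\S5]{Shi20}, both problems reduce to the even part by Kac induction. This is due to E.~Letzter \cite{Let96}, C.-W.~Chen and K.~Coulembier \cite{CheCou20}, and Chen and V.~Mazorchuk \cite{CheMaz21}. For basic classical Lie superalgebras, Coulembier \cite{Cou16} described the primitive spectrum through extensions between simple highest weight supermodules.

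The queer Lie superalgebra $\q(n)$ has no distinguished parabolic subalgebra, and no formula of Kazhdan--Lusztig type is known for its category $\mathcal O$ in general; see \cite{BruDav19}. Mazorchuk \cite{Maz10} solved both problems for $n=2$. Regular strongly typical blocks were treated by A.~Frisk and Mazorchuk \cite{FriMaz09}. Coulembier and Mazorchuk \cite{CouMaz16} obtained partial results on primitive ideals, in particular for generic weights. Chen, Coulembier and Mazorchuk \cite{CCM21} reduced the classification of simple supermodules to that of simple $\mathfrak{sl}_n$-modules together with information on the category $\mathcal O$ of $\q(n)$. To our knowledge, neither a classification of the primitive ideals nor an explicit parametrization of the simple supermodules was known for general $n$.

Our first purpose is to solve both problems for $\q(n)$. Let $J(\lambda)$ be the annihilator of the simple supermodule $L(\lambda)$ of highest weight $\lambda\in\C^n$. In \S\ref{sec:crystal} we recall partially defined operators $\te_a$ ($a\in\C$) on $\C^n$, each of which raises one coordinate by $1$ according to a bracketing rule. A suitable product $\ee$ of them makes $\lambda$ \emph{positive}, that is, all coordinates of $\ee\lambda$ have positive real part. Let $P(\lambda)$ be the family of Robinson--Schensted insertion tableaux of the subwords of $\lambda$ lying in the various cosets of $\Z$.

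\medskip
\noindent{\bf Theorem (Theorem~\ref{thm:prim}).}
{\it Let $\lambda,\mu\in\C^n$, and choose $\ee$ so that $\ee\lambda$ is positive. Then $J(\lambda)=J(\mu)$ if and only if $\ee\mu$ is defined and $P(\ee\lambda)=P(\ee\mu)$.}

\medskip
\noindent{\bf Theorem (Theorem~\ref{thm:simple}).}
{\it For each $\lambda\in\C^n$ there are an explicit primitive ideal $I$ of $U(\gl_n)$ and an explicit bijection between the simple $\q(n)$-supermodules with annihilator $J(\lambda)$, up to parity change, and the simple $\gl_n$-modules with annihilator $I$.}

\medskip
No typicality, integrality or finiteness is assumed. For integer and half-integer weights, the first theorem says that the Knuth relations of Joseph's classification are replaced by the plactic relations of types $B$ and $C$ (Remark~\ref{rem:Lec}). The second restricts to weight modules, Harish-Chandra modules and similar classes. It also gives the Gelfand--Kirillov dimension of every $L(\lambda)$.

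The proofs use translation functors. Passing to the top of a crystal string is familiar from modular branching rules \cite{Kle05} and from \cite{ChuRou08}. Coulembier and Musson \cite{CouMus18} used crystals to translate primitive ideals of $\gl(m|n)$. Our main step is a ring-theoretic form of this idea (Proposition~\ref{prp:top}), which applies to arbitrary supermodules. Up to a finite-dimensional simple factor, it identifies a corner of a matrix ring over one primitive quotient with another primitive quotient.

Our second purpose is a counterpart in positive characteristic, which is numerical but holds in complete generality.

\medskip
\noindent{\bf Theorem (Theorem~\ref{thm:p}).}
{\it Let $\g$ be a finite-dimensional restricted Lie superalgebra over an algebraically closed field of characteristic $p>2$, and let $\chi\in\g_\eve^*$. The number of simple $U_\chi(\g)$-supermodules up to parity change equals the number of simple $U_\chi(\g_\eve)$-modules.}

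\medskip
We do not determine the inclusions between primitive ideals or the characters of the $L(\lambda)$, and our method over $\C$ does not cover the orthosymplectic series.

Section~\ref{sec:prelim} collects facts on corners, on $\q(n)$ and on crystals. Section~\ref{sec:transl} studies translation functors on arbitrary supermodules. The classification is proved in Section~\ref{sec:class}, which ends with applications and examples. Section~\ref{sec:p} treats positive characteristic. An appendix contains a fact on affine Sergeev superalgebras.

\section{Preliminaries}\label{sec:prelim}

The base field is $\C$, except in Section~\ref{sec:p}. Ideals and submodules are graded, and $\Pi$ is the parity change functor. A simple supermodule $M$ is of \emph{type $\QQ$} if $M\cong\Pi M$, and of \emph{type $\MM$} otherwise. For an ideal $J$ of a superalgebra, $\Irr(J)$ is the set of simple supermodules with annihilator exactly $J$, up to isomorphism and parity change. We call $J$ \emph{primitive} if $\Irr(J)\neq\emptyset$. Primitive ideals are prime in the graded sense.

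\subsection{Corners}

\begin{lemm}\label{prp:corner}
Let $A$ and $U'$ be superalgebras of countable dimension. Assume that the zero ideal of $A$ is primitive, and let $\pi\in A$ be a non-zero even idempotent. Suppose that $B:=\pi A\pi$ has a finite-dimensional subalgebra $C$ whose inclusion extends to a surjective homomorphism $C\otimes U'\to B$.
\begin{enumerate}
\item $C$ is simple, and $B\cong C\otimes U'/J'$ for an ideal $J'$ of $U'$.
\item For $M\in\Irr(0)$, the $U'$-supermodule $\pi M$ is a finite direct sum of copies of $M'$ and $\Pi M'$ for one $M'\in\Irr(J')$. Up to parity, $M'$ determines $\pi M$ as a $C\otimes U'$-supermodule.
\item The map $M\mapsto M'$ is a bijection $\Irr(0)\to\Irr(J')$. It either preserves all types or reverses all types.
\end{enumerate}
\end{lemm}

\begin{proof}
The superalgebra $B$ is prime. Ideals $\mathfrak c,\mathfrak c'$ of $C$ generate ideals of $B$ with product $\mathfrak c\mathfrak c'B$. So $C$ is prime, and hence simple. It is therefore a matrix superalgebra over $\C$ or over the Clifford superalgebra $\C\oplus\C c$, where $c^2=1$. Matrices are removed by Morita equivalence, so we may assume $C=\C\oplus\C c$.

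Taking supercommutators with $c$ shows that every ideal of $C\otimes U'$ has the form $C\otimes J'$. A simple $C\otimes U'$-supermodule is finitely generated over $U'$. It thus has a simple quotient $M'$, and embeds in $C\otimes M'$. We now use Dixmier's form of Schur's lemma. If $M'$ is of type $\MM$, then $C\otimes M'$ is simple of type $\QQ$. If $M'$ is of type $\QQ$, it is the sum of a simple supermodule of type $\MM$ and its parity shift.

Finally, $M\mapsto\pi M$ is a bijection from the simple $A$-supermodules not killed by $\pi$ to the simple $B$-supermodules. It matches the faithful ones, because $\pi\mathfrak a\pi\ne0$ for every non-zero ideal $\mathfrak a$ of the prime superalgebra $A$.
\end{proof}

\subsection{Queer Lie Superalgebras}

Let $V=\C^n\otimes\C^{1|1}=V_1\oplus\dots\oplus V_n$. Let $\zeta=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $c=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ act on $\C^{1|1}$. The Lie superalgebra $\g=\q(n)$ is the supercentralizer of $c$ in $\gl(V)$. It has the basis
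\[
e_{rs}=E_{rs},\qquad f_{rs}=E_{rs}\,\zeta c\qquad(1\le r,s\le n),
\]
where the $E_{rs}$ are the matrix units of $\C^n$. Set $U=U(\g)$ and $U_0=U(\g_\eve)=U(\gl_n)$, and let $Z_0$ be the centre of $U_0$.

We take the diagonal Cartan subalgebra $\h$ and the upper triangular Borel subalgebra $\mathfrak b$. Weights are identified with elements of $\C^n$, and $V_r$ has weight $\delta_r$, the $r$-th basis vector. We write $\mu\preceq\lambda$ if $\lambda-\mu$ is a sum of positive roots.

For a finite-dimensional $\h$-supermodule $\uu$ of a single weight $\lambda$, we call $M(\uu)=U\otimes_{U(\mathfrak b)}\uu$ a \emph{standard supermodule of weight $\lambda$}. Up to parity there is one simple $\h$-supermodule $\uu(\lambda)$ of weight $\lambda$. It is of type $\QQ$ exactly when $d_\lambda:=\#\{r\mid\lambda_r\neq0\}$ is odd; see \cite{CheWan12} or \cite[\S4.1]{Shi20}. The supermodule $M(\lambda)=M(\uu(\lambda))$ has a unique simple quotient $L(\lambda)$, which has the same type as $\uu(\lambda)$. Put $J(\lambda)=\Ann\,L(\lambda)$.

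For $\gl_n$ we write $M_0(\nu)$, $L_0(\nu)$ and $I(\nu)=\Ann\,L_0(\nu)$. Let $\rho$ be half the sum of the positive roots.

The following is Musson's theorem. We recall the argument, since $\q(n)$ is not simple.

\begin{lemm}\label{prp:Musson}
Every primitive ideal of $U$ has the form $J(\lambda)$.
\end{lemm}

\begin{proof}
Let $M\in\Irr(J)$. It is finitely generated over $U_0$, so it has a simple $U_0$-quotient $N$. By Duflo's theorem $I:=\Ann\,N$ equals some $I(\nu)$. The supermodules coinduced from $N$ and from $L_0(\nu)$ both have the annihilator $J_1=\{u\mid Uu\subseteq IU\}$. The first contains $M$, and the second has finite length with factors of the form $L(\lambda)$. As $J$ is prime, $J\supseteq J(\lambda)\supseteq J_1$ for one of these factors.

Now $U/J_1$ embeds in a matrix algebra over $U_0/I$, and $U_0/I$ is a quotient of a subalgebra of $U/J$. Hence $\GK\,U/J(\lambda)\le\GK\,U/J$. A non-zero ideal of $U/J(\lambda)$ contains a regular element by Goldie's theorem, so factoring it out lowers the Gelfand--Kirillov dimension. Thus $J=J(\lambda)$.
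\end{proof}

For $b\in\C$ set
\[
w_\lambda(b)=\#\{r\mid\lambda_r=b\}-\#\{r\mid\lambda_r=-b\}.
\]
By a theorem of Sergeev (see \cite[\S2.3]{CheWan12}), there are central elements of $U$ acting on $M(\lambda)$ by the odd power sums of the $\lambda_r$. Consequently:
\begin{equation}\label{eq:Sergeev}
\text{the central character of $L(\lambda)$ determines $w_\lambda$.}
\end{equation}

\subsection{Crystals and Tableaux}\label{sec:crystal}

Fix $a\in\C$. The \emph{$a$-signature} of $\lambda\in\C^n$ is the word obtained by the following substitutions.
\begin{itemize}
\item If $a\notin\{0,-1\}$, replace each coordinate in $\{a,-a-1\}$ by $+$, and each coordinate in $\{a+1,-a\}$ by $-$.
\item If $a\in\{0,-1\}$, replace $-1$, $0$, $1$ by ${+}{+}$, ${+}{-}$, ${-}{-}$ respectively.
\end{itemize}
All other coordinates are ignored. Cancel adjacent pairs ${-}{+}$ repeatedly. There remain $\ve_a(\lambda)$ signs $+$, followed by $\varphi_a(\lambda)$ signs $-$.

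If $\ve_a(\lambda)>0$, then $\te_a\lambda$ is obtained by adding $1$ to the coordinate carrying the rightmost remaining $+$. If $\varphi_a(\lambda)>0$, then $\tf_a\lambda$ is obtained by subtracting $1$ from the coordinate carrying the leftmost remaining $-$. Otherwise they are undefined. The two operators are mutually inverse. We put $\te_a^{\max}\lambda=\te_a^{\,\ve_a(\lambda)}\lambda$.

The number $\ve_a(\lambda)-\varphi_a(\lambda)$ is $w_\lambda(a)-w_\lambda(a+1)$ times a positive constant depending only on $a$. Since $w_\lambda$ has finite support,
\begin{equation}\label{eq:wt}
\text{$w_\lambda$ and the family $(\ve_a(\lambda)-\varphi_a(\lambda))_{a\in\C}$ determine each other.}
\end{equation}

\begin{deff}
We write $\lambda\equiv\mu$ if every product of operators $\te_a,\tf_a$ is defined on $\lambda$ exactly when it is defined on $\mu$. We call $\lambda$ \emph{positive} if $\re\lambda_r>0$ for all $r$. We call it \emph{generic} if, in addition, $|\re(\lambda_r-\lambda_s)|>2n$ for all $r\ne s$.
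\end{deff}

If $\lambda$ is positive and $w_\mu=w_\lambda$, then $\mu$ is a permutation of $\lambda$.

Order each coset of $\Z$ in $\C$ by real part. Let $P(\lambda)$ be the family, indexed by the cosets, of the row insertion tableaux of the corresponding subwords of $\lambda$. We use the following classical facts \cite{LLT02}.
\begin{itemize}
\item $P(\lambda)=P(\mu)$ if and only if $\lambda$ and $\mu$ are connected by Knuth moves on three consecutive coordinates in one coset, and by interchanges of neighbouring coordinates in different cosets.
\item On positive weights, the operators $\te_a,\tf_a$ with $\re a>0$ are the usual coplactic operators. They commute with $P$ and preserve the shapes of the tableaux.
\end{itemize}

\begin{lemm}\label{prp:straight}
For every $\lambda$ there is a product $\ee$ of operators $\te_a$ such that $\ee\lambda$ is generic. If $\lambda$ is positive, operators with $\re a>0$ suffice.
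\end{lemm}

\begin{proof}
We show by induction on $r$ that the real parts of the first $r$ coordinates can be made larger than any given $N>0$. The operators never lower a coordinate, and we may assume $\re\lambda_r\ge-N$. First make the real parts of the first $r-1$ coordinates larger than $N+1$.

Suppose that the $r$-th coordinate $a$ still has $\re a\le N$. Then no earlier coordinate contributes to the $a$-signature. So a sign $+$ of the $r$-th coordinate is not cancelled, and $\te_a^{\max}$ raises this coordinate. Repeating this completes the induction. In particular $\lambda$ can be made positive.

Now let $\lambda$ be positive. If $a$ is a coordinate and $a+1$ is not, then $\te_a$ is defined and raises one copy of $a$. So we can move a coordinate of largest real part as far up as we like. We then do the same with the largest of the remaining ones, stopping well below the first, and so on.
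\end{proof}

\begin{lemm}\label{prp:pos}
If $\lambda$ is positive and $\lambda\equiv\mu$, then $P(\lambda)=P(\mu)$.
\end{lemm}

\begin{proof}
By \eqref{eq:wt}, $\mu$ is a permutation of $\lambda$. Apply operators $\tf_a$ with $\re a>0$ to $\lambda$ for as long as possible, and apply the same operators to $\mu$. In each coset we obtain two lattice words with the same content, and these have the same insertion tableau. Applying the inverse operators gives $P(\lambda)=P(\mu)$.
\end{proof}

We shall use the theorem of Joseph and Vogan in the following form; see \cite[Kap.~5 and~10]{Jan83}.

\begin{thm}\label{prp:Joseph}
Suppose that $\nu+\rho$ has distinct coordinates and that $\nu'+\rho$ is a permutation of it. Then $I(\nu)=I(\nu')$ if and only if $P(\nu+\rho)=P(\nu'+\rho)$. Moreover $\GK\,L_0(\nu)=\frac12(n^2-\sum_jm_j^2)$, where the $m_j$ are the lengths of all columns of $P(\nu+\rho)$.
\end{thm}

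\section{Translation of Arbitrary Supermodules}\label{sec:transl}

\subsection{Translation Functors}

The material of this subsection is known; see \cite{HKS11,BruDav17}. Let $\tau\in\End V\otimes\End V$ be the supersymmetry, and set
\begin{equation}\label{eq:Omega}
\begin{split}
\Omega&=\sum_{r,s}\big(E_{rs}\zeta\otimes e_{sr}+E_{rs}c\otimes f_{sr}\big)\\
&=\tau+(1\otimes c)\,\tau\,(1\otimes c)=\tau-(c\otimes1)\,\tau\,(c\otimes1).
\end{split}
\end{equation}
This is a $\g$-invariant element of $\End V\otimes\g$. It defines a natural $\g$-endomorphism $x$ of $V\otimes M$, for any supermodule $M$.

Number the factors $V$ of $V^{\otimes k}\otimes M$ from the right. Let $x_j$ be the operator $x$ for the $j$-th factor and everything to its right. Let $c_j$ be $c$ acting on the $j$-th factor, and let $s_j$ interchange the factors $j$ and $j+1$. These operators supercommute with $\g$.

They define an action of the \emph{affine Sergeev superalgebra} $H_k$ \cite[Ch.~14]{Kle05}. Thus the $x_j$ commute with each other, the $c_j$ generate a Clifford superalgebra, and the $s_j$ generate a symmetric group permuting the $c_j$. Furthermore $x_j$ anticommutes with $c_j$ and commutes with the other $c_i$, the element $s_j$ commutes with $x_i$ for $i\ne j,j+1$, and
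\begin{equation}\label{eq:Serg}
s_jx_j=x_{j+1}s_j-1-c_jc_{j+1}.
\end{equation}
The superalgebra $H_k$ is free of rank $2^kk!$ over $\C[x_1,\dots,x_k]$. The symmetric polynomials in the $x_j^2$ are central.

Call $M$ \emph{admissible} if, for every $k$, the operator $x_k$ on $V^{\otimes k}\otimes M$ satisfies a non-zero polynomial equation. For such $M$, let $E_aM$ be the generalized eigenspace of $x^2$ on $V\otimes M$ for the eigenvalue $a(a+1)$. This defines an exact functor on admissible supermodules. The superalgebra $H_k$ preserves $E_a^kM$, since this is the generalized eigenspace for a character of the central elements above.

\begin{prop}\label{prp:std}
Let $\uu$ have weight $\lambda$. Then $M(\uu)$ is admissible, and $E_aM(\uu)$ has a filtration with factors $M(V_r\otimes\uu)$, one for each $r$ with $\lambda_r\in\{a,-a-1\}$.
\end{prop}

\begin{proof}
Let $F_r\subseteq V\otimes M(\uu)$ be generated by $(V_1\oplus\dots\oplus V_r)\otimes\uu$. Then $F_r/F_{r-1}\cong M(V_r\otimes\uu)$. Let $v\in V_r$ and $m\in\uu$. The terms of $\Omega$ with raising operators in the second factor kill $v\otimes m$. For $j<r$, the terms involving $e_{rj}$ and $f_{rj}$ send $v\otimes m$ to $-\zeta v\otimes m$ and $\zeta v\otimes m$ modulo $F_{r-1}$, so they cancel.

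Hence $x$ preserves the filtration, and acts on the generators of $F_r/F_{r-1}$ by $\zeta\otimes e_{rr}+c\otimes f_{rr}$. The square of this operator is $1\otimes(e_{rr}^2+e_{rr})$. So $x^2$ acts on $F_r/F_{r-1}$ by $\lambda_r(\lambda_r+1)$. Iterating gives admissibility.
\end{proof}

Let $J$ be a primitive ideal, and set
\[
A_k=\End(V^{\otimes k})\otimes U/J.
\]
The actions above come from a homomorphism $H_k\otimes U\to A_k$. The superalgebra $A_k$ acts faithfully on $V^{\otimes k}\otimes M$ for each $M\in\Irr(J)$, and in particular for some $M=L(\lambda)$, by Lemma~\ref{prp:Musson}. So the image of $H_k$ is finite-dimensional, and every $U/J$-supermodule $M$ is admissible. Moreover
\[
E_a^kM=\pi_k(V^{\otimes k}\otimes M),
\]
where $\pi_k\in A_k$ is an idempotent which is a polynomial in the $x_j^2$. It commutes with $H_k\otimes U$.

Let $\ve_a(J)$ be the largest $k$ with $\pi_k\ne0$. It is at most $2n$, by Proposition~\ref{prp:std}. For any $M\in\Irr(J)$ it is the largest $k$ with $E_a^kM\ne0$.

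\subsection{The Top of a String}

The next lemma needs no finiteness assumption on $M$.

\begin{lemm}\label{prp:key}
Let $M$ be admissible with $E_a^{k+1}M=0$. Every $H_k\otimes U$-submodule $Y$ of $E_a^kM$ has the form $E_a^kY_0$ for a $U$-submodule $Y_0$ of $M$.
\end{lemm}

\begin{proof}
Put $Y_{k+1}=0$ and $Y_k=Y$. For $j<k$, let $Y_j\subseteq V^{\otimes j}\otimes M$ be the image of $V^*\otimes Y_{j+1}$ under the contraction $\ev\otimes1$. Then $Y_j$ is an $H_j\otimes U$-submodule, and $Y_{j+1}\subseteq V\otimes Y_j$. In particular $Y\subseteq E_a^kY_0$. For the opposite inclusion it suffices to prove
\[
E_aY_j\subseteq Y_{j+1}\qquad(0\le j\le k).
\]
For $j=k$ this is the hypothesis. Let $j<k$, and assume the claim for $j+1$. Contracting $V^*$ with the first factor of $Y_{j+1}$ gives a surjection
\[
\phi:\ V\otimes V^*\otimes Y_{j+1}\longrightarrow(V\otimes Y_j)/Y_{j+1}.
\]
By naturality $x\phi=\phi(\Omega_{12}+\Omega_{13})$, where the subscripts refer to the three factors on the left.

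Let $\eta\in V\otimes V^*$ be the canonical element. The operator $\tau$ maps $V\otimes V^*$ into $\C\eta$. By the last expression in \eqref{eq:Omega}, $\Omega$ maps $V\otimes V^*$ into the span of $\eta$ and $(c\otimes1)\eta$. For $y\in Y_{j+1}$, the contractions of $\eta\otimes y$ and $(c\otimes1)\eta\otimes y$ are $y$ and $c_{j+1}y$. Both lie in $Y_{j+1}$. Hence $\phi\Omega_{12}=0$, and so
\[
x\phi=\phi\,\Omega_{13}.
\]

Now interchange the first two factors. Then $\Omega_{13}$ becomes $1\otimes x$ on $V^*\otimes(V\otimes Y_{j+1})$, and the contraction becomes $(\ev\otimes1)(1\otimes s_{j+1})$. The generalized eigenspace of $\Omega_{13}^2$ for $a(a+1)$ becomes $V^*\otimes E_aY_{j+1}$. By induction it lies in $V^*\otimes Y_{j+2}$. As $Y_{j+2}$ is stable under $s_{j+1}$, this eigenspace is contracted into $Y_{j+1}$, so it is killed by $\phi$. Therefore $a(a+1)$ is not an eigenvalue of $x^2$ on $(V\otimes Y_j)/Y_{j+1}$, which is the claim for $j$.
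\end{proof}

\begin{prop}\label{prp:top}
Let $J$ be a primitive ideal of $U$, and let $k=\ve_a(J)$.
\begin{enumerate}
\item There are a primitive ideal $J^{(a)}$ and a finite-dimensional simple superalgebra $C$ such that $\pi_kA_k\pi_k\cong C\otimes U/J^{(a)}$.
\item For $M\in\Irr(J)$, the supermodule $E_a^kM$ is a finite direct sum of copies of one simple supermodule $M^{(a)}$ and of $\Pi M^{(a)}$. The map $M\mapsto M^{(a)}$ is a bijection $\Irr(J)\to\Irr(J^{(a)})$.
\item The maps $M\mapsto M^{(a)}$ and $J\mapsto J^{(a)}$ are injective on the sets of all simple supermodules, up to parity, and of all primitive ideals, with $\ve_a=k$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $A=A_k$ and $\pi=\pi_k$. The left regular $A$-supermodule has the form $V^{\otimes k}\otimes M$ for a $U/J$-supermodule $M$, and then $E_a^kM=\pi A$. Let $Y\subseteq\pi A\pi$ be the image of $H_k\otimes U$, multiplied by $\pi$. By Lemma~\ref{prp:key} we have $Y=\pi A'$, where $A'=V^{\otimes k}\otimes Y_0$ is a left ideal of $A$. This left ideal contains $Y$, and hence $\pi$. Thus $\pi A\pi\subseteq Y$. In other words, $H_k\otimes U\to\pi A\pi$ is surjective. Now (1) and (2) follow from Lemma~\ref{prp:corner}, with $C$ the image of $H_k$.

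For (3), note that $C$ is a simple quotient of $H_k$ in which each $x_j^2$ has the single eigenvalue $a(a+1)$. By Lemma~\ref{prp:Kato} there is only one such quotient. So $C$ does not depend on $J$.

Let $M_1,M_2$ be simple, with $\ve_a=k$ and $M_1^{(a)}=M_2^{(a)}$. By Lemma~\ref{prp:corner}(2), after a parity change there is an isomorphism $E_a^kM_1\cong E_a^kM_2$ of $H_k\otimes U$-supermodules. By Lemma~\ref{prp:key}, its graph is $E_a^kY_0$ for a submodule $Y_0$ of $M_1\oplus M_2$. This submodule is none of $0$, $M_1$, $M_2$, $M_1\oplus M_2$. Hence $M_1\cong M_2$.

Finally, suppose $J_1^{(a)}=J_2^{(a)}$, with $\ve_a(J_1)=\ve_a(J_2)=k$. By (2) we can choose $M_i\in\Irr(J_i)$ with $M_1^{(a)}=M_2^{(a)}$. Then $M_1\cong M_2$ up to parity, so $J_1=J_2$.
\end{proof}

\section{The Classification for $\q(n)$}\label{sec:class}

\subsection{The Signature Rule}

Rules of the following kind appear in \cite{KleShc12,BruDav17}. We give a proof which covers all $a$ and $\lambda$ at once.

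\begin{prop}\label{prp:sign}
We have $\ve_a(J(\lambda))=\ve_a(\lambda)$ and $L(\lambda)^{(a)}=L(\te_a^{\max}\lambda)$.
\end{prop}

\begin{proof}
We drop the index $a$ from $\ve_a$, $\varphi_a$ and $\te_a$. Write $\ve'(\lambda)=\ve(J(\lambda))$ and $L(\lambda)^{(a)}=L(\psi\lambda)$. By Proposition~\ref{prp:top}(3), $\psi$ is injective on the weights with a given value of $\ve'$.

For a subquotient $M$ of some $V^{\otimes k}\otimes M(\uu)$, define a formal sum $[M]$ of exponentials by
\[
\ch M=[M]\prod_{\alpha>0}\frac{1+\e^{-\alpha}}{1-\e^{-\alpha}}.
\]
Then $[M(\uu)]=(\dim\uu)\,\e^\lambda$ if $\uu$ has weight $\lambda$. Also $[L(\lambda)]$ is a positive multiple of $\e^\lambda$ plus terms $\e^\mu$ with $\mu\prec\lambda$. Proposition~\ref{prp:std} and exactness give
\[
[E_aM]=2\,\mathsf E[M],\qquad\text{where}\quad
\mathsf E\,\e^\mu=\sum_{r:\ \mu_r\in\{a,-a-1\}}\e^{\mu+\delta_r}.
\]

Partition $\C$ into the sets $\{a,a+1\}$ and $\{-a-1,-a\}$ and singletons. If $a\in\{0,-1\}$, the first two sets are merged into $\{-1,0,1\}$. A \emph{class} is a product $\mathcal C\subseteq\C^n$ of $n$ parts of this partition. Classes are finite, and $\mathsf E$ preserves the span of each class. Let $[M]_{\mathcal C}$ be the part of $[M]$ supported on $\mathcal C$.

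Let $u_+,u_-$ be a basis of a plane. Let $\mathsf E$ act on its tensor powers as the derivation $u_+\mapsto u_-\mapsto0$. The span of $\mathcal C$ is an $\mathsf E$-equivariant quotient of such a tensor power, with one factor for each sign of the signature. On a coordinate in $\{-1,0,1\}$ the quotient map is
\[
u_+\otimes u_+\mapsto2\e^{-1},\qquad u_\pm\otimes u_\mp\mapsto\e^0,\qquad u_-\otimes u_-\mapsto\e^1.
\]
For $\mu\in\mathcal C$, take the tensor spelled by the signature of $\mu$. In the two positions of each cancelled pair, replace $u_-\otimes u_+$ by $u_-\otimes u_+-u_+\otimes u_-$, which is killed by $\mathsf E$. Let $v_\mu$ be the image of the result. The two signs of a cancelled pair belong to different coordinates, so interchanging them subtracts a positive root. Hence $v_\mu$ is a positive multiple of $\e^\mu$ plus lower terms, and the $v_\mu$ form a basis. Moreover
\begin{equation}\label{eq:v}
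\mathsf E^{\ve(\mu)}v_\mu=\ve(\mu)!\,v_{\te^{\max}\mu},\qquad\mathsf E^{\ve(\mu)+1}v_\mu=0.
\end{equation}
Let $\mathcal C$ be the class of $\lambda$, and write
\[
[L(\lambda)]_{\mathcal C}=\sum_{\mu\preceq\lambda}b_\mu v_\mu,\qquad b_\lambda\neq0.
\]

First we show $\ve'(\lambda)\ge\ve(\lambda)$. Let $k$ be the largest value of $\ve(\mu)$ with $b_\mu\ne0$. As $\te^k$ is injective, \eqref{eq:v} shows that $\mathsf E^k[L(\lambda)]\ne0$. Thus
\begin{equation}\label{eq:ineq}
\ve'(\lambda)\ge\ve(\mu)\quad\text{whenever }b_\mu\ne0,
\end{equation}
and in particular for $\mu=\lambda$.

Next we show $\ve'(\lambda)\le\ve(\lambda)$. Write $v_\lambda=\sum_{\mu\preceq\lambda}b'_\mu[L(\mu)]$, a possibly infinite sum with $b'_\lambda\ne0$. Let $k\le2n$ be the largest value of $\ve'(\mu)$ with $b'_\mu\ne0$. Then $\mathsf E^kv_\lambda$ is a combination, with non-zero coefficients, of the $[L(\psi\mu)]$ with $b'_\mu\ne0$ and $\ve'(\mu)=k$. The weights $\psi\mu$ are distinct and lie below $\lambda+k\delta_1$. So $\mathsf E^kv_\lambda\ne0$, and $\ve(\lambda)\ge k\ge\ve'(\lambda)$. We have proved that $\ve'=\ve$.

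Finally let $k=\ve(\lambda)$. The supermodule $L(\psi\lambda)$ is a quotient of $E_a^kM(\lambda)$, so $\psi\lambda\in\mathcal C$ by Proposition~\ref{prp:std}. Also $\ve(\psi\lambda)=0$, since $E_a^{k+1}L(\lambda)=0$. By \eqref{eq:v} and \eqref{eq:ineq}, the vector $v_{\te^k\lambda}$ occurs in $\mathsf E^k[L(\lambda)]_{\mathcal C}$. The latter is a multiple of $[L(\psi\lambda)]_{\mathcal C}$. Hence
\[
\te^k\lambda\preceq\psi\lambda.
\]
Let $S$ be the set of weights in $\mathcal C$ with $\ve=k$ and with the same coordinate sum as $\lambda$. Let $S'$ be the set of weights in $\mathcal C$ with $\ve=0$ whose coordinate sum is larger by $k$. On $\mathcal C$, the coordinate sum determines $\varphi-\ve$. So $\te^k:S\to S'$ is bijective. The map $\psi:S\to S'$ is injective. Thus $\psi\circ\te^{-k}$ is a permutation of the finite ordered set $S'$ which moves each element weakly upwards. It must be the identity.
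\end{proof}

\begin{cor}\label{prp:transl}
\begin{enumerate}
\item If $J(\lambda)=J(\mu)$, then $\ve_a(\lambda)=\ve_a(\mu)$ and $\varphi_a(\lambda)=\varphi_a(\mu)$ for all $a$.
\item If $\te_a$ is defined on $\lambda$ and $\mu$, then $J(\lambda)=J(\mu)$ if and only if $J(\te_a\lambda)=J(\te_a\mu)$.
\item If $\te_a$ is defined on $\lambda$, there is a bijection $\Irr(J(\lambda))\to\Irr(J(\te_a\lambda))$. It sends $M$ to the unique $M'$ with $M'^{(a)}=M^{(a)}$, and in particular $L(\lambda)$ to $L(\te_a\lambda)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Proposition~\ref{prp:sign}, \eqref{eq:Sergeev} and \eqref{eq:wt}. By Propositions~\ref{prp:top}(3) and~\ref{prp:sign}, each equality in (2) is equivalent to the conjunction of $\ve_a(\lambda)=\ve_a(\mu)$ and $J(\te_a^{\max}\lambda)=J(\te_a^{\max}\mu)$. In (3), both sets are in bijection with $\Irr(J(\te_a^{\max}\lambda))$, by Proposition~\ref{prp:top}(2).
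\end{proof}

\subsection{Generic Weights}

Let $\lambda$ be generic. Let $\bar\lambda$ be its rearrangement with decreasing real parts, and write $\lambda=\sigma\bar\lambda$ with $\sigma\in\mathfrak S_n$. Set
\[
\lambda^\natural=\sigma(\bar\lambda+\rho)-\rho.
\]
Let $\mathfrak m\subset Z_0$ be the maximal ideal killing $M_0(\bar\lambda)$. For a $Z_0$-finite module $X$, let $X_{\mathfrak m}$ be its generalized eigenspace at $\mathfrak m$. The next result is close to \cite{FriMaz09,CouMaz16}. We prove it in the form we need.

\begin{prop}\label{prp:generic}
Let $\lambda$ be generic.
\begin{enumerate}
\item For $M\in\Irr(J(\lambda))$, the $\gl_n$-module $M_{\mathfrak m}$ is a finite direct sum of copies of a simple module $N$. The map $M\mapsto N$ is a bijection $\Irr(J(\lambda))\to\Irr(I(\lambda^\natural))$, and it sends $L(\lambda)$ to $L_0(\lambda^\natural)$.
\item If $P(\mu)=P(\lambda)$, then $J(\mu)=J(\lambda)$.
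\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\mu=\sigma'\bar\lambda$ be any permutation of $\lambda$. Over $\gl_n$, the supermodule $M(\mu)$ has a finite filtration with factors $M_0(\mu-\beta_S)$. Here $\beta_S$ is the sum of a set $S$ of positive roots, and each $S$ contributes $\dim\uu(\mu)$ factors. The coordinates of $\rho-\beta_S$ have absolute value less than $n/2$. By genericity, $\mu-\beta_S+\rho$ is conjugate to $\bar\lambda+\rho$ only if $\rho-\beta_S=\sigma'\rho$, and this holds for exactly one $S$. So $M(\mu)_{\mathfrak m}$ is non-zero and is filtered by copies of $M_0(\mu^\natural)$.

By \eqref{eq:Sergeev}, $\ch L(\lambda)$ is a linear combination of the characters of these $M(\mu)$, in which $\ch M(\lambda)$ has coefficient $1$. The weights $\mu^\natural$ are distinct. Hence $L(\lambda)_{\mathfrak m}\ne0$.

Put $A=U/J(\lambda)$. The image of $Z_0$ in $A$ is finite-dimensional. Let $\pi\ne0$ be its idempotent belonging to $\mathfrak m$. For large $j$, the $U_0$-bimodule $\pi A\pi$ is a quotient of
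\[
(U/U\mathfrak m^j)_{\mathfrak m}\cong\big({\textstyle\bigwedge}\g_\odd\otimes U_0/\mathfrak m^jU_0\big)_{\mathfrak m}.
\]
If $\beta\ne0$ is a weight of $\bigwedge\g_\odd$, then the coordinates of $\bar\lambda+\rho+\beta$ still have strictly decreasing real parts. So this weight is not conjugate to $\bar\lambda+\rho$. Thus the projective functor $(\bigwedge\g_\odd\otimes-)_{\mathfrak m}$ acts on the classes of the Verma modules at $\mathfrak m$ as a multiple of the identity. By Bernstein and Gelfand \cite[\S3]{BerGel80}, a projective functor is determined by this action. So on modules killed by a power of $\mathfrak m$, our functor is a finite direct sum of identity functors.

It follows that $\pi A\pi$ is a quotient of a finite direct sum of copies of the bimodule $U_0/\mathfrak m^jU_0$. The adjoint action of $\gl_n$ is semisimple. Therefore the centralizer $C$ of $U_0$ in $\pi A\pi$ is finite-dimensional, and $\pi A\pi=CU_0$. Lemma~\ref{prp:corner} now gives a bijection $\Irr(J(\lambda))\to\Irr(I)$ for an ideal $I$ of $U_0$. The image of $L(\lambda)$ is a simple quotient of $M(\lambda)_{\mathfrak m}$, so it is $L_0(\lambda^\natural)$. Hence $I=I(\lambda^\natural)$.

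(2) The weight $\mu$ is a permutation of $\lambda$. The words $\lambda^\natural+\rho$ and $\mu^\natural+\rho$ arise from $\lambda$ and $\mu$ by one substitution of letters, which preserves order and congruence modulo $\Z$. So $I(\mu^\natural)=I(\lambda^\natural)$ by Theorem~\ref{prp:Joseph}.

Let $M\in\Irr(J(\lambda))$ correspond to $L_0(\mu^\natural)$. Up to parity it is a quotient of $U\otimes_{U_0}L_0(\mu^\natural)$, so $M=L(\mu')$ for some $\mu'$. By \eqref{eq:Sergeev}, $\mu'$ is a permutation of $\lambda$. Part (1) for $\mu'$ gives $\mu'^\natural=\mu^\natural$, that is, $\mu'=\mu$. Thus $J(\mu)=J(\lambda)$.
\end{proof}

\subsection{Primitive Ideals}

\begin{thm}\label{thm:prim}
For $\lambda,\mu\in\C^n$, the following are equivalent.
\begin{enumerate}
\item $J(\lambda)=J(\mu)$.
\item $\lambda\equiv\mu$.
\item For some, or equivalently every, product $\ee$ of operators $\te_a$ such that $\ee\lambda$ is positive, $\ee\mu$ is defined and $P(\ee\lambda)=P(\ee\mu)$.
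\item $\mu$ is obtained from $\lambda$ by a sequence of steps, each of which replaces a subword $u$ of at most three consecutive coordinates by a word $u'\equiv u$ of the same length.
\end{enumerate}
Hence $\lambda\mapsto J(\lambda)$ induces a bijection from $\C^n/{\equiv}$ onto the set of primitive ideals of $U(\q(n))$.
\end{thm}

\begin{proof}
Assume (1). By Corollary~\ref{prp:transl}(1), each operator $\te_a$ or $\tf_a$ is defined on $\lambda$ exactly when it is defined on $\mu$. By Corollary~\ref{prp:transl}(2), the two results again satisfy (1). This gives (2). Lemma~\ref{prp:pos} shows that (2) implies (3) for every $\ee$.

Assume (3) for some $\ee$. By Lemma~\ref{prp:straight}, further operators with $\re a>0$ make $\ee\lambda$ generic. They commute with $P$, so we may assume that $\ee\lambda$ is generic. Then $J(\ee\lambda)=J(\ee\mu)$ by Proposition~\ref{prp:generic}(2), and Corollary~\ref{prp:transl}(2) gives (1).

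It remains to treat (4). Suppose that two weights differ by one step, which replaces $u$ by $u'$. The reduced signatures of $u$ and $u'$ agree for all $a$. So an operator is defined on both weights or on neither. It either changes the same coordinate outside the subword, or replaces $u$ and $u'$ by their images. In both cases the results again differ by one step. Hence (4) implies (2).

Conversely, assume (3). Then $\ee\lambda$ and $\ee\mu$ are connected by Knuth moves and interchanges. These are steps, by the implication from (3) to (2) for words of length at most three. Applying the inverse of $\ee$ to this chain gives (4).

The last assertion follows from Lemma~\ref{prp:Musson}.
\end{proof}

\begin{rem}\label{rem:Lec}
On $\Z^n$ and $(\frac12+\Z)^n$ our operators define the tensor powers of the vector crystals of types $B_\infty$ and $C_\infty$. The steps in (4) are then the relations of length three in the plactic monoids of C.~Lecouvey \cite{Lec02,Lec03}. His relation contracting a column, which changes the length, plays no role.
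\end{rem}

\subsection{Simple Supermodules}

\begin{thm}\label{thm:simple}
Let $\lambda\in\C^n$. Choose a product $\ee$ of operators $\te_a$ such that $\ee\lambda$ is generic, and put $\nu=(\ee\lambda)^\natural$. The maps of Corollary~\ref{prp:transl}(3) and Proposition~\ref{prp:generic}(1) compose to a bijection
\[
\Irr(J(\lambda))\overset{\sim}{\longrightarrow}\Irr(I(\nu)),\qquad M\longmapsto N,
\]
with the following properties.
\begin{enumerate}
\item $L(\lambda)$ corresponds to $L_0(\nu)$.
\item Over $\gl_n$, each of $M$ and $N$ is a subquotient of the tensor product of the other with a finite-dimensional rational $\mathrm{GL}_n$-module.
\item $M$ is of type $\QQ$ if and only if $d_\lambda$ is odd.
\end{enumerate}
Consequently the simple $\q(n)$-supermodules, up to isomorphism and parity change, are parametrized without repetition by the pairs $(\lambda,N)$. Here $\lambda$ runs over a set of representatives of $\C^n/{\equiv}$, with one $\ee$ fixed for each, and $N$ runs over the simple $\gl_n$-modules with annihilator $I((\ee\lambda)^\natural)$.
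\end{thm}

\begin{proof}
Bijectivity and (1) have been proved. For (2), recall that $M^{(a)}$ is a submodule of $V^{\otimes k}\otimes M$. By adjunction, $M$ is a quotient of $V^{*\otimes k}\otimes M^{(a)}$. In the last step $N$ is a $\gl_n$-submodule of the supermodule concerned. That supermodule is then a quotient of $U\otimes_{U_0}N\cong\bigwedge\g_\odd\otimes N$.

By Lemma~\ref{prp:corner}(3), each step either preserves all types or reverses all types. Simple $\gl_n$-modules are of type $\MM$. So all members of $\Irr(J(\lambda))$ have the type of $L(\lambda)$, which gives (3). The final assertion follows from Theorem~\ref{thm:prim}.
\end{proof}

\subsection{Applications and Examples}

Theorem~\ref{thm:simple}(2) gives the following at once.

\begin{cor}
Let $\mathcal S$ be a class of $\gl_n$-modules closed under subquotients and under tensor products with finite-dimensional rational modules. In Theorem~\ref{thm:simple}, $M$ lies in $\mathcal S$ if and only if $N$ does.
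\end{cor}

This applies to weight modules with finite multiplicities, and to modules that are locally finite over a given subalgebra. So every classification of such simple $\gl_n$-modules yields one for $\q(n)$.

\begin{cor}
Let $\ee\lambda$ be positive, and let $m_1,m_2,\dots$ be the lengths of all columns of $P(\ee\lambda)$. Then
\[
\GK\,L(\lambda)=\tfrac12\Big(n^2-\sum_jm_j^2\Big).
\]
\end{cor}

\begin{proof}
Passing from a positive weight to a generic one does not change the shapes. Now apply Theorem~\ref{thm:simple}(1),(2) and Theorem~\ref{prp:Joseph}.
\end{proof}

\begin{ex}
Let $n=3$. The product $\te_0^3\te_1$ sends $(1,-1,0)$ to $(2,1,1)$, and $(-2,2,0)$ to $(1,2,1)$. Both words have the insertion tableau with rows $11$ and $2$. Hence
\[
J(1,-1,0)=J(-2,2,0),
\]
although the two weights are not conjugate under the Weyl group. Both simple supermodules have Gelfand--Kirillov dimension $2$.

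The product $\te_0\te_1^2\te_0^2$ sends $(0,-1,1)$ to $(2,1,2)$, and $(-1,1,0)$ to $(2,2,1)$. These words are Knuth equivalent, so $J(0,-1,1)=J(-1,1,0)$.
\end{ex}

\section{Simple Supermodules in Positive Characteristic}\label{sec:p}

Let $\Bbbk$ be algebraically closed of characteristic $p>2$. Let $\g$ be any finite-dimensional restricted Lie superalgebra over $\Bbbk$, for instance that of an algebraic supergroup. If $p=3$ we require $[y,[y,y]]=0$ for odd $y$, as usual. For $\chi\in\g_\eve^*$, let $U_\chi(\g)$ be the quotient of $U(\g)$ by the central elements $y^p-y^{[p]}-\chi(y)^p$, $y\in\g_\eve$. Every simple $\g$-supermodule is a finite-dimensional $U_\chi(\g)$-supermodule for a unique $\chi$.

Let $K_\chi(\g)$ be the Grothendieck group of finite-dimensional $U_\chi(\g)$-supermodules, modulo the relations $[M]=[\Pi M]$. It is free on the simple supermodules up to parity change, and it is a module over the ring $K_0(\g)$.

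\begin{thm}\label{thm:p}
The restriction map $K_\chi(\g)\to K_\chi(\g_\eve)$ is injective, with finite cokernel of order prime to $p$. In particular, the number of simple $U_\chi(\g)$-supermodules up to parity change equals the number of simple $U_\chi(\g_\eve)$-modules.
\end{thm}

\begin{proof}
We use the Frobenius functor, as in \cite{Ost20}. Let $W$ be a finite-dimensional $U_0(\g)$-supermodule, that is, one with $\chi=0$. Let $\sigma$ be the cyclic permutation of the factors of $W^{\otimes p}$, and put $t=\sigma-1$. Under $\sigma$, the space $W^{\otimes p}$ is the sum of a free module and a trivial module. The trivial module is spanned by the $w^{\otimes p}$, for $w$ in a homogeneous basis of $W$.

Hence $\operatorname{Ker}t/\operatorname{Im}t^{p-1}$ is spanned by the $w^{\otimes p}$. It is a trivial $\g$-supermodule, because
\[
y\cdot w^{\otimes p}=t^{p-1}\big(yw\otimes w^{\otimes(p-1)}\big)\qquad(y\in\g).
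\]
Also $\operatorname{Im}t^j/\operatorname{Im}t^{j+1}\cong\operatorname{Im}t^{p-1}$ for $1\le j\le p-1$, and $W^{\otimes p}/(\operatorname{Ker}t+\operatorname{Im}t)\cong\operatorname{Im}t^{p-1}$. Therefore
\begin{equation}\label{eq:Fr}
[W]^p=\dim W+p\,[\operatorname{Im}t^{p-1}]\quad\text{in }K_0(\g).
\end{equation}

Let $\mathsf{Ind}=U(\g)\otimes_{U(\g_\eve)}-$. This functor is exact and preserves $\chi$. By the tensor identity, $\mathsf{Ind}\circ\mathsf{Res}$ is multiplication by $[\mathsf{Ind}\,\Bbbk]$. By the PBW theorem, $\mathsf{Res}\circ\mathsf{Ind}$ is multiplication by $[\bigwedge\g_\odd]$. Both supermodules have dimension $2^{\dim\g_\odd}$, which is prime to $p$. By \eqref{eq:Fr} for $\g$ and for $\g_\eve$, both composites are invertible modulo $p$. So $\mathsf{Res}$ is a map of free abelian groups of finite rank which is bijective modulo $p$. The theorem follows.
\end{proof}

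\begin{ex}
Let $\g=\q(n)$. Suppose that $\chi$ corresponds under the trace form of $\gl_n$ to a matrix with Jordan blocks of sizes $n_1,\dots,n_m$. The simple $U_\chi(\gl_n)$-modules were classified by Kac--Weisfeiler and Friedlander--Parshall; see \cite{Jan98}. From their result, $U_\chi(\q(n))$ has exactly $\prod_i\binom{p+n_i-1}{n_i}$ simple supermodules up to parity change.
\end{ex}

\appendix

\section{Affine Sergeev Superalgebras}

The following is a form of Kato's theorem.

\begin{lemm}\label{prp:Kato}
Let $z\in\C$. Up to isomorphism and parity change, $H_k$ has at most one finite-dimensional simple supermodule on which every $x_j^2$ has the single eigenvalue $z$.
\end{lemm}

\begin{proof}
For $z=0$ this is proved in \cite[\S16.3]{Kle05}. That reference treats integral parameters, so we give a proof for $z=b^2\ne0$.

Let $X$ be such a supermodule. It is the sum of $2^k$ simultaneous generalized eigenspaces for $x_j=\pm b$, and the $c_j$ permute these simply transitively. Let $X_+$ be the one on which all signs are $+$. Let $\sigma_j\in\End X_+$ be $s_j$ followed by the projection to $X_+$. The projection kills $c_jc_{j+1}X_+$. So \eqref{eq:Serg} gives
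\[
f\sigma_j=\sigma_j\,s_j(f)+\partial_j(f),\qquad\partial_j(f)=\frac{f-s_j(f)}{x_{j+1}-x_j},
\]
for every polynomial $f$ in $x_1,\dots,x_k$.

Choose a homogeneous common eigenvector $v\in X_+$ of the $x_j$. For $w\in\mathfrak S_k$, let $\sigma_w$ be the product of the $\sigma_j$ along a fixed reduced word. Let $f$ be homogeneous of degree $d$ in the variables $x_j-b$. Then $f\sigma_wv=0$ if $\ell(w)<d$, and $f\sigma_wv=\partial_{w^{-1}}(f)\,v$ if $\ell(w)=d$. The divided differences of length $d$ are linearly independent functionals on the polynomials of degree $d$. Hence the vectors $\sigma_wv$ are linearly independent, and $\dim X\ge2^kk!$.

On the other hand, $X$ is a quotient of $H_k\otimes_{\C[x_1,\dots,x_k]}\C v$, which has dimension $2^kk!$. So $X$ is isomorphic to this induced supermodule, which depends only on $b$ and the parity of $v$.
\end{proof}

\end{document}
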